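\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calF}{\mathcal{F}}
\DeclareMathOperator{\mst}{mst}
\DeclareMathOperator{\opt}{opt}

\title{The convex relaxation of multimaterial branched transport\\ is tight up to a universal constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

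\begin{document}
\maketitle

\begin{abstract}
We consider multimaterial branched transport, in which $m$ materials are routed between prescribed sources and sinks and the cost per unit length is a concave power of the weight that moves together. Replacing the cost of the discrete vector-valued flux by its convex envelope gives a relaxation that is not exact. The best general bound known to us for the ratio of the two optimal values is $O(\log m)$.

We show that this ratio is bounded by a universal constant. The constant does not depend on the number of materials, their amounts, the exponent, or the underlying network or metric space. Hence every instance has a calibration that certifies optimality up to this constant, and a routing within a constant factor of the global optimum can be computed in randomized polynomial time.

For arbitrary concave costs, we construct one routing that is nearly optimal for all costs at once. The factor lost is a constant in $\R^n$ and on planar networks, and $O(\log m/\log\log m)$ in general. The main tool is a graded version of light spanners that exists in every metric space with absolute constants.
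\end{abstract}

\section{Introduction}\label{sec:intro}

If the unknown of an optimization problem may only take finitely many vector values, a natural approach is to replace its pointwise cost by the convex envelope. The value of this approach depends on how much is lost in the relaxation. Clason, Tameling, and Wirth \cite{CTW} develop it for three model problems and ask for a more precise description of when it returns admissible solutions. For their two control problems the optimal value is unchanged, because mixed values can be imitated by rapid oscillation. Their third problem, multimaterial branched transport, is different. The flux lives on the edges of a network, oscillation is not available, and even the optimal values may disagree. The present work bounds this loss.

Specifically, let $G=(V,E)$ be a finite connected network with edge lengths $\ell(e)>0$. Every street consists of two parallel edges, or \emph{lanes}, so that opposite flows do not block each other. For $i=1,\dots,m$, an amount $m_i>0$ of material $i$ has to be moved from $s_i\in V$ to $t_i\neq s_i$. A flux is a function $u:E\to\R^m$ with $Su=z$, where $Su$ denotes inflow minus outflow and $z=\sum_i m_ie_i(\delta_{t_i}-\delta_{s_i})$. Materials may not be split. The admissible values and their costs are therefore
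\[
\calM=\Big\{\pm\sum_{i\in I}m_ie_i : I\subset\{1,\dots,m\}\Big\},\qquad
c\Big(\pm\sum_{i\in I}m_ie_i\Big)=\tau(w(I)),\qquad w(I)=\sum_{i\in I}w_i,
\]
with weights $w_i>0$ and a concave function $\tau$. We compare the discrete problem
\begin{equation}\label{eq:P}
\min\Big\{\sum_{e\in E}\ell(e)\,c(u(e)) : Su=z,\ u(e)\in\calM\text{ for all }e\Big\}
\end{equation}
with its convex relaxation
\begin{equation}\label{eq:R}
\min\Big\{\sum_{e\in E}\ell(e)\,g(u(e)) : Su=z\Big\},\qquad g=(c+\delta_\calM)^{**},
\end{equation}
where $\delta_\calM$ is the indicator functional of $\calM$. In \cite{CTW}, the constraint $Su=z$ is imposed through a quadratic penalty; \eqref{eq:R} is the limit for vanishing regularization parameter.

\paragraph{Motivation}
The standard cost in branched transport is $\tau(w)=w^\alpha$ with $0\le\alpha\le1$. The cost $c(v)=|v|_2$ used in \cite{CTW} corresponds to $\alpha=\frac12$ and $w_i=m_i^2$. The case $\alpha=1$ is a shortest path problem, and $\alpha=0$ is an oriented Steiner forest problem.

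The computations in \cite{CTW} returned essentially admissible fluxes, so one might hope that the relaxation is exact, at least generically. This fails already for two materials on a planar network (Proposition~\ref{prop:inexact}). A relaxed flux can spread each material over many paths and share each of them with different partners, and the opportunities for doing so grow with $m$. The question is whether the relaxation still captures the true cost when there are many materials.

\paragraph{Main results}
The answer is affirmative on every network.

\begin{theorem}[universal tightness]\label{thm:main}
There is an absolute constant $C$ such that for $\tau(w)=w^\alpha$ with any $\alpha\in[0,1]$, every network, and every collection of materials,
\[
\min\eqref{eq:R}\ \le\ \min\eqref{eq:P}\ \le\ C\,\min\eqref{eq:R}.
\]
\end{theorem}

We prove this in arbitrary metric spaces, so it also covers transport in $\R^n$ with a constant independent of $n$. The proof is constructive and gives a randomized polynomial-time algorithm with a constant approximation factor.

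For general concave $\tau$, we obtain a routing that does not depend on $\tau$. Its cost is within a constant factor of the relaxed optimum on planar networks and in $\R^n$ (the constant now depends on $n$). On arbitrary networks the factor is $O(\log m/\log\log m)$, which is the best possible order for a routing independent of $\tau$.

The constant we obtain in Theorem~\ref{thm:main} is very large, about $2\cdot10^7$. The content of the theorem is that it is independent of all data, and we have not tried to optimize it.

\paragraph{Related work}
Branched transport goes back to Gilbert \cite{Gilbert}; see \cite{BCM} for the general theory. Its convex relaxation and the associated calibrations were introduced in \cite{MM,MMT} and extended in \cite{CMMPT} to the oriented mailing problem, which is the Euclidean version of \eqref{eq:P}. Numerical methods based on the relaxation are studied in \cite{MOV,BO,CTW}. It was observed in \cite{Bonafini} that it need not be exact for Steiner trees in the plane.

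In combinatorial optimization, \eqref{eq:P} is known as uniform multicommodity buy-at-bulk network design. Tree embeddings give a logarithmic approximation factor \cite{AA,FRT}. For general concave costs, Andrews \cite{Andrews} excluded every constant factor unless $\mathrm{NP}\subset\mathrm{ZPTIME}(N^{\operatorname{polylog}N})$; his cost consists of a fixed charge and a linear term. Constant factors are known if all materials have the same sink \cite{GMM,Talwar}, where Goel and Post \cite{GP} found one tree that serves all concave costs. They are also known for the rent-or-buy cost $\min\{w,M\}$ \cite{GKPR,FKLS}. For many source--sink pairs, we are not aware of an earlier constant bound for $w^\alpha$ with $0<\alpha<1$, or for general concave costs in the plane.

Our proof builds on several of these ideas.
\begin{itemize}
\item The reduction to rent-or-buy costs and the selection of geometrically spaced levels follow \cite{GP}. Random sampling of materials is due to \cite{GKPR}, and we use the cost shares of \cite{FKLS} without change.
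\item Light spanners were applied to network design with one cable type in \cite{MP}. Merging components that are close relative to their size is common in work on Steiner forests, e.g., \cite{BKM}.
\item Our spanner combines ball growing \cite{Awerbuch} with an amortization over scales of the kind developed in \cite{CW,BLW,LS}.
\end{itemize}
The new steps are the reduction to backbones that each material enters only once (Proposition~\ref{prop:backbone}), the graded spanner (Theorem~\ref{thm:spanner}), and their combination (Theorem~\ref{thm:routing}).

\paragraph{Organization}
Section~\ref{sec:framework} formulates both problems in metric spaces and discusses duality and the failure of exactness. Section~\ref{sec:backbones} extracts a backbone from the relaxed problem for each rent-or-buy cost. Section~\ref{sec:spanners} constructs graded spanners. Section~\ref{sec:tight} combines the two and proves the main results. Finally, Section~\ref{sec:algorithm} turns the construction into an algorithm.

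\section{Convex analysis framework}\label{sec:framework}

Let $(X,d)$ be a metric space containing the set $T=\{s_1,t_1,\dots,s_m,t_m\}$ of \emph{terminals}, and let $d_i=d(s_i,t_i)>0$. A \emph{cost function} is a nondecreasing concave $\tau:[0,\infty)\to[0,\infty)$ with $\tau(0)=0$. A jump at $0$ is allowed, and $w^0$ stands for the function equal to $1$ for $w>0$. Every cost function is subadditive and satisfies
\begin{equation}\label{eq:scaling}
\theta\,\tau(w/\theta)\le\max\{\theta,1\}\,\tau(w)\qquad\text{for all }\theta>0.
\end{equation}

A \emph{routing} $P=(P_1,\dots,P_m)$ consists of finite sequences $P_i$ of distinct points leading from $s_i$ to $t_i$. Let $w_P(x,y)$ be the total weight of the materials that step directly from $x$ to $y$. We set
\[
\calE_\tau(P)=\sum_{(x,y)}d(x,y)\,\tau(w_P(x,y)),\qquad \calD_\tau=\inf_P\calE_\tau(P).
\]
A \emph{relaxed flow} is a finitely supported family of numbers $\mu(x,y,I)\ge0$, indexed by $x,y\in X$ and $I\subset\{1,\dots,m\}$, such that
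\begin{equation}\label{eq:flow}
\sum_{x,y}\sum_{I\ni i}\mu(x,y,I)(\delta_y-\delta_x)=\delta_{t_i}-\delta_{s_i}\qquad\text{for all }i.
\end{equation}
Its cost is $\sum\mu(x,y,I)\,d(x,y)\,\tau(w(I))$, and $\calR_\tau$ denotes the infimum of this cost. Every routing defines a relaxed flow of the same cost, so $\calR_\tau\le\calD_\tau$.

\begin{proposition}[relation to the network problems]\label{prop:network}
Let $X=V$ with the shortest path metric of $G$. Then
$\calR_\tau\le\min\eqref{eq:R}\le\min\eqref{eq:P}\le\calD_\tau$.
\end{proposition}
\begin{proof}
Let $u$ be feasible for \eqref{eq:R} with finite cost. For an edge $e$ from $x$ to $y$, write $u(e)$ as a convex combination of elements of $\calM$ that attains $g(u(e))$. Add the coefficient of $\sum_{i\in I}m_ie_i$ to $\mu(x,y,I)$, and that of its negative to $\mu(y,x,I)$. This gives a relaxed flow of no larger cost. The second inequality holds since $g\le c$ on $\calM$.

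For the third, replace each step $(x,y)$ of a routing by a fixed shortest path in $G$, erase loops, and use one lane for each direction. The load of a lane is at most the sum of the loads of the steps whose paths use it. By monotonicity and subadditivity of $\tau$, the cost does not increase.
\end{proof}

A \emph{calibration} is a family of functions $\varphi_1,\dots,\varphi_m:X\to\R$ such that $\sum_{i\in I}\varphi_i$ is $\tau(w(I))$-Lipschitz for every $I$. Its \emph{value} is $\sum_i\big(\varphi_i(t_i)-\varphi_i(s_i)\big)$.

\begin{proposition}[duality]\label{prop:dual}
The largest value of a calibration is $\calR_\tau$.
\end{proposition}
\begin{proof}
Testing \eqref{eq:flow} with $\varphi_i$ and summing over $i$ shows that no value exceeds $\calR_\tau$. On each finite set $X'$ with $T\subset X'\subset X$, linear programming duality gives a calibration of value at least $\calR_\tau$. We may normalize it by $\varphi_i(s_i)=0$, so that $|\varphi_i(x)|\le\tau(w_i)d(x,s_i)$. By Tychonoff's theorem and the finite intersection property, such a calibration exists on all of $X$.
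\end{proof}

In particular, for $X=\R^n$ the number $\calR_\tau$ is also a lower bound for any relaxation to vector-valued measures for which calibrations give lower bounds. We next show that a constant factor in Theorem~\ref{thm:main} cannot be avoided.

\begin{proposition}[failure of exactness]\label{prop:inexact}
Let $\tau(w)=w^\alpha$ with $0<\alpha<1$, $m=2$, and $w_1=w_2=1$. There is a planar network on which $\min\eqref{eq:R}<\min\eqref{eq:P}$ for an open set of street lengths.
\end{proposition}
\begin{proof}
Arrange four \emph{bridges} $b_{jk}$, $j,k\in\{1,2\}$, in a square. Each is a street of length $\varepsilon$ with an entrance and an exit. Add twelve streets of length $1$ that form two rows $s_1\to b_{j1}\to b_{j2}\to t_1$ and two columns $s_2\to b_{1k}\to b_{2k}\to t_2$, always arriving at entrances and leaving from exits. Send half of material $1$ along each row and half of material $2$ along each column. This has relaxed cost at most $6+2^{1+\alpha}\varepsilon$.

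An admissible flux contains a path for each material, and deleting the rest does not increase its cost. There are three cases.
\begin{itemize}
\item The paths are a row and a column. They share one bridge, so the cost is at least $6+(2+2^\alpha)\varepsilon$.
\item They are not a row and a column, and they share no unit street. Then they use at least seven unit streets.
\item They share a unit street. After contracting the bridges, their union is a connected graph that contains all four terminals. It contains at least three bridges, since only a diagonal pair is adjacent to all terminals and such a pair does not connect them. Hence it has at least six unit streets, and the cost is at least $5+2^\alpha$.
\end{itemize}
All three bounds exceed $6+2^{1+\alpha}\varepsilon$ if $2^{1+\alpha}\varepsilon<2^\alpha-1$. Both optimal values depend continuously on the lengths.
\end{proof}

Finally, we reduce general costs to the \emph{rent-or-buy costs} $\tau_M(w)=\min\{w,M\}$, $M>0$. For these we write $\calE_M$ and $\calR_M$. The cost of a fixed flow is linear in $\tau$, and hence
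\begin{equation}\label{eq:superadd}
\sum_k\nu_k\calR_{M_k}\le\calR_\tau\qquad\text{whenever }\nu_k\ge0\text{ and }\sum_k\nu_k\tau_{M_k}\le\tau .
\end{equation}

\begin{lemma}[decomposition of the cost]\label{lem:decomp}
For every cost function $\tau$ there is a finite sum $\tilde\tau=\sum_k\nu_k\tau_{M_k}$ with $\nu_k\ge0$ such that $\tilde\tau\le\tau$ everywhere and $\tilde\tau(w(I))=\tau(w(I))$ for all $I$.
\end{lemma}
\begin{proof}
Interpolate $\tau$ linearly between the numbers $w(I)$, and continue it by a constant. Let $M_k$ be the positive nodes and $\nu_k$ the decrease in slope at $M_k$.
\end{proof}

\section{Backbones}\label{sec:backbones}

For the cost $\tau_M$, an edge can be bought at price $M$ per unit length or rented by each material separately. An optimal path may alternate many times between bought and rented edges. We show that, up to a constant factor, it suffices to rent only near the two endpoints.

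From now on, graphs are finite and undirected, with vertices in $X$. An edge $e=xy$ has length $|e|=d(x,y)$, and $|F|$ is the total length of a graph $F$. A \emph{backbone} is a graph $F$ with vertex set $T$. Let $T_i(F)$ be the set of vertices of those components of $F$ whose total length is at least $d_i$. We define the \emph{access costs}
\[
r_i(F)=\min\big\{d_i,\ d(s_i,T_i(F))+d(t_i,T_i(F))\big\},\qquad A(F)=\sum_iw_i\,r_i(F),
\]
where the distance to the empty set is infinite.

We use two known facts about Steiner forests. Fix a graph and a family of pairs $(s_i,t_i)$. For a set $\Sigma$ of indices, let $\opt(\Sigma)$ be the least length of a subgraph that connects $s_i$ to $t_i$ for every $i\in\Sigma$. For a subgraph $B$, let $d_B$ be the shortest path distance when the edges of $B$ are given length zero.

\begin{theorem}[Steiner forests]\label{thm:cited}\mbox{}
\begin{enumerate}
\item \emph{\cite{AKR,GW}} Let $x_e\ge0$ be numbers whose sum is at least $1$ over every cut that separates a pair in $\Sigma$. Then $\opt(\Sigma)\le2\sum_ex_e|e|$.
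\item \emph{\cite{FKLS}} There is a deterministic polynomial-time algorithm that computes a forest $B(\Sigma)$ connecting all pairs in $\Sigma$, and there are numbers $\xi_i(\Sigma)\ge0$, $i\in\Sigma$, such that
\[
|B(\Sigma)|\le2\opt(\Sigma),\qquad\sum_{i\in\Sigma}\xi_i(\Sigma)\le\opt(\Sigma),\qquad d_{B(\Sigma\setminus\{i\})}(s_i,t_i)\le3\,\xi_i(\Sigma).
\]
\end{enumerate}
\end{theorem}

\begin{proposition}[existence of backbones]\label{prop:backbone}
For every $M>0$, a randomized polynomial-time procedure that only uses the distances between terminals returns a backbone $F$ with
\[
\E\big[M|F|+A(F)\big]\le40\,\calR_M .
\]
If $M\le\min_iw_i$, then $A(F)=0$.
\end{proposition}
\begin{proof}
Let $\pi_i=\min\{1,w_i/M\}$, and let $\Sigma$ contain each index $i$ independently with probability $\pi_i$. We will use that
\begin{equation}\label{eq:sampling}
w_i(1-\pi_i)\le M\pi_i,\qquad M\Pr(I\cap\Sigma\neq\emptyset)\le\tau_M(w(I)).
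\end{equation}

\emph{Step 1: A routing for the cost $\tau_M$.} This step is the argument of \cite{GKPR}, with the relaxed value as the benchmark. Let $\opt$ and $B$ refer to the complete graph on $T$, and let $\mu$ be any relaxed flow. Define $x_e$ as the sum of $\mu(x,y,I)$ over both orientations $(x,y)$ of $e$ and all $I$ that meet $\Sigma$. By \eqref{eq:flow}, these numbers satisfy the cut condition in Theorem~\ref{thm:cited}\,(i) on the finite set of points used by $\mu$. Removing the nonterminal vertices from the resulting forest at most doubles its length. Thus $\opt(\Sigma)\le4\sum_ex_e|e|$, and \eqref{eq:sampling} gives
\[
M\,\E\opt(\Sigma)\le4\calR_M .
\]
Let $Q_i$ be a simple path from $s_i$ to $t_i$ that attains $d_{B(\Sigma)}(s_i,t_i)$. This distance is zero if $i\in\Sigma$. Since $\Sigma\setminus\{i\}$ is independent of the event $i\in\Sigma$,
\[
w_i\,\E\,d_{B(\Sigma)}(s_i,t_i)=w_i(1-\pi_i)\,\E\,d_{B(\Sigma\setminus\{i\})}(s_i,t_i)\le3M\,\E\big[1_{i\in\Sigma}\,\xi_i(\Sigma)\big].
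\]
Let $I_e=\{i:e\in Q_i\}$ and $\mathcal U=\sum_e|e|\,\tau_M(w(I_e))$. We obtain
\begin{equation}\label{eq:U}
\E\,\mathcal U\le\E\Big[M|B(\Sigma)|+\sum_iw_i\,d_{B(\Sigma)}(s_i,t_i)\Big]\le5M\,\E\opt(\Sigma)\le20\,\calR_M .
\end{equation}

\emph{Step 2: A backbone.} Fix the paths $Q_i$ and number the materials so that $d_1\ge\dots\ge d_m$. Draw an independent copy $\Sigma'$ of $\Sigma$ and set $F=\bigcup_{j\in\Sigma'}Q_j$. By \eqref{eq:sampling}, $M\,\E|F|\le\mathcal U$.

Call an edge of $Q_i$ \emph{covered} if it lies on some $Q_j$ with $j\in\Sigma'$ and $j\le i$. Let $\rho_i$ be the total length of the uncovered edges of $Q_i$. We claim that $r_i(F)\le\rho_i$. If no edge is covered, then $\rho_i\ge d_i$. Otherwise, the first and the last covered edge each lie on a path $Q_j\subset F$ of length at least $d_j\ge d_i$. Their endpoints therefore belong to $T_i(F)$, and they are reached from $s_i$ and $t_i$ along disjoint sets of uncovered edges. This proves the claim. Using \eqref{eq:sampling} once more,
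\begin{align*}
\E A(F)&\le\sum_e|e|\sum_{i\in I_e}w_i\prod_{j\in I_e,\,j\le i}(1-\pi_j)
\le M\sum_e|e|\sum_{i\in I_e}\pi_i\prod_{j\in I_e,\,j<i}(1-\pi_j)\\
&=M\sum_e|e|\Pr(I_e\cap\Sigma'\ne\emptyset)\le\mathcal U .
\end{align*}
Together with \eqref{eq:U}, this gives the estimate. If $M\le\min_iw_i$, then every index is sampled and all $\rho_i$ vanish.
\end{proof}

\section{Graded spanners}\label{sec:spanners}

A backbone is short, but paths within it may be long. We would like to replace it by a graph that is both short and nearly preserves distances, which is impossible in general metric spaces. For a concave cost, however, long detours are harmless if they take place on a small part of the network, where many materials travel together. The following notion captures this. We write $\mst(T')$ for the length of a minimum spanning tree of a finite set $T'\subset X$.

\begin{definition}\label{def:graded}
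A \emph{graded spanner} for $T'$ with parameters $(\sigma;\lambda_0,\dots,\lambda_J)$ consists of graphs $N_0,\dots,N_J$ with the following properties.
\begin{enumerate}
\item $|N_j|\le\lambda_j\mst(T')$ for all $j$.
\item Any two points $p,p'\in T'$ are joined by a walk in which every edge is assigned a \emph{grade} $j$ with the edge belonging to $N_j$, and the edges of each grade have total length at most $\sigma\,d(p,p')$.
\end{enumerate}
\end{definition}

For $J=0$, this is the usual notion of a light spanner.

\begin{theorem}[existence of graded spanners]\label{thm:spanner}
Let $T'$ be a finite metric space and $q\ge2$. Then $T'$ has a graded spanner with vertices in $T'$ and parameters
\[
\sigma=3000,\qquad\lambda_j=3000\,q^{1-j},\qquad 0\le j\le J=\lfloor\log_q\#T'\rfloor .
\]
\end{theorem}

We begin with pairs at a single scale.

\begin{lemma}[a single scale]\label{lem:single}
Let $U\subset T'$ and $\delta>0$. There are graphs $N_0,\dots,N_J$ on $U$ with edges of length at most $\delta$ and $|N_j|\le q^{1-j}\delta\,\#U$ such that any two points of $U$ at distance at most $\delta$ are joined by a walk with at most two edges of each grade.
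\end{lemma}
\begin{proof}
Call two points adjacent if their distance is at most $\delta$. Choose a point, and let $B_h$ be the set of points within $h$ steps of it. Let $r\ge0$ be the least integer with $\#B_{r+1}\le q\,\#B_r$. Then $q^r\le\#B_r$, so $r\le J$. Moreover, $\#B_h\le q^{h-r}\#B_r$ for all $h\le r+1$.

Take a breadth-first search tree of $B_{r+1}$, and give the edges between layers $h-1$ and $h$ the grade $j=r+1-h$. There are at most $q^{1-j}\#B_r$ edges of grade $j$. Every adjacent pair with a point in $B_r$ lies in $B_{r+1}$, and the walk through the root uses at most two edges of each grade. Now delete $B_r$ and repeat with the remaining points. The deleted sets partition $U$, which gives the length bound.
\end{proof}

Applying this at every scale would lose a factor equal to the number of scales. To avoid the loss, we maintain an auxiliary tree and add edges only where this tree can be shortened by a comparable amount.

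\begin{proof}[Proof of Theorem~\ref{thm:spanner}]
We assume $\#T'\ge2$ and build the graphs in rounds. We regard the current graph $N_0$ as a union of intervals, with path metric $d_0$. Then $d\le d_0$ on $T'$, and adding edges can only decrease $d_0$.

At the start of the round with scale $\rho$, we have a finite metric tree $H$ with root $o$, a $1$-Lipschitz map $\iota:H\to N_0$, and \emph{anchors} $a(p)\in H$ such that
\begin{equation}\label{eq:anchor}
d_0\big(p,\iota(a(p))\big)\le\rho\qquad\text{for all }p\in T'.
\end{equation}
The root is at the top of $H$, and \emph{depth} means distance from the root. Initially, $H=N_0$ is a minimum spanning tree, $\iota$ and $a$ are the identity, and $\rho$ is the smallest distance between two points of $T'$. Each round will join all pairs at distance at most $\rho$ and produce a tree $H'$ for the scale $29\rho$.

\emph{Step 1: Trimming.} Let $H_1$ be the subtree consisting of $o$ and all points from which a descending path of length $\rho$ starts. Every point of $H$ is within $\rho$ of $H_1$. We move each anchor to the nearest point of $H_1$, so that \eqref{eq:anchor} holds with $2\rho$. If $H_1=\{o\}$, then $d_0\le4\rho$ on $T'$, and we end the round with $H'=H_1$.

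Otherwise, let $n_1\ge1$ be the number of leaves of $H_1$, not counting the root. Below each leaf a path of length $\rho$ has been removed, and these paths are disjoint. Hence
\begin{equation}\label{eq:leaves}
\rho\,n_1\le|H|-|H_1| .
\end{equation}
The root, the leaves, and the branch points divide $H_1$ into at most $2n_1$ \emph{arcs}. We regard each arc as containing its lower end but not its upper end.

\emph{Step 2: Stations.} Choose a maximal set $W\subset T'$ of \emph{stations} whose anchors have mutual distances greater than $\rho$ in $H_1$. Every $p\in T'$ has a station $p^*$ whose anchor is within $\rho$ of $a(p)$. Therefore
\begin{equation}\label{eq:station}
d(p,p^*)\le d_0(p,p^*)\le5\rho .
\end{equation}
Order the stations by the depth of their anchors, breaking ties arbitrarily. We distinguish two kinds of special stations.
\begin{itemize}
\item A station $p$ is \emph{exposed} if $a(p)=o$, or if $a(p)$ is less than $27\rho$ below the upper end of its arc. There are at most $1+54n_1\le55n_1$ exposed stations.
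\item A station $p$ is \emph{redundant} if it is not exposed and there is an earlier station $\hat p$ with $d(p,\hat p)\le22\rho$ whose anchor is more than $27\rho$ from $a(p)$ in $H_1$. We fix one such $\hat p$.
\end{itemize}
Let $U$ be the set of exposed and redundant stations. If $p,p'\in W\setminus U$ and $d(p,p')\le22\rho$, then their anchors are within $27\rho$ of each other, since otherwise the later one would be redundant. Thus
\begin{equation}\label{eq:ordinary}
d_0(p,p')\le31\rho\qquad\text{for all }p,p'\in W\setminus U\text{ with }d(p,p')\le22\rho .
\end{equation}

\emph{Step 3: Joining close pairs.} Add the graphs from Lemma~\ref{lem:single} for $U$ and $\delta=11\rho$. In addition, if $p\in U$ has a station of $W\setminus U$ within distance $11\rho$, add an edge of grade $0$ from $p$ to one such station.

Consider two stations at distance at most $11\rho$. If both are in $U$, they are joined by the lemma. If neither is, they are joined by \eqref{eq:ordinary}. If exactly one is, its additional edge leads to a station of $W\setminus U$ within $22\rho$ of the other, and \eqref{eq:ordinary} applies again. In each case the walk has length at most $42\rho$ in each grade. By \eqref{eq:station}, any two points of $T'$ at distance at most $\rho$ are therefore joined by a walk of length at most $52\rho$ in each grade.

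\emph{Step 4: Shortening the tree.} For a redundant station $p$, let $Z_p$ be the open segment of length $27\rho$ directly above $a(p)$. It lies in one arc, and it contains neither a branch point nor $a(\hat p)$. Every point of $H_1$ lies in at most $27$ of these segments.

Draw an arrow from $p$ to another redundant station $p'$ if $Z_{p'}$ contains $a(p)$ or $a(\hat p)$. At most $54$ arrows leave each station. Every subgraph thus has a vertex of degree at most $108$, and the graph can be colored with $109$ colors. Let $U'$ be a largest color class. The segments $Z_p$, $p\in U'$, are pairwise disjoint, because of two overlapping segments the lower one contains the anchor of the upper one. They also contain none of the points $a(p)$, $a(\hat p)$ with $p\in U'$.

For each $p\in U'$, add the edge $p\hat p$ to $N_0$, delete $Z_p$ from $H_1$, and join $a(p)$ to $a(\hat p)$ by a new segment of length $26\rho$. There is a walk in $N_0$ from $\iota(a(p))$ through $p$ and $\hat p$ to $\iota(a(\hat p))$ of length at most $2\rho+22\rho+2\rho$. Hence $\iota$ extends to the new segment as a $1$-Lipschitz map.

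The resulting space $H'$ is connected. Indeed, from any remaining point of $H_1$ we can move upward until we reach $o$ or an anchor $a(p)$ with $p\in U'$. In the second case we pass to $a(\hat p)$ and continue. The stations of $U'$ met in this way strictly decrease in the chosen order, so we arrive at $o$. Since equally many segments were deleted and added, $H'$ is a tree. We move every anchor in a deleted segment to the lower end of that segment. Then \eqref{eq:anchor} holds for $H'$ with $29\rho$.

By construction, $|H_1|-|H'|=\rho\,\#U'$. Together with \eqref{eq:leaves}, this yields
\begin{equation}\label{eq:amortize}
\rho\,\#U\le55\rho\,n_1+109\rho\,\#U'\le109\,\big(|H|-|H'|\big).
\end{equation}

\emph{Step 5: Summation.} We stop after the first round in which $\rho$ is at least the diameter of $T'$. A pair $p,p'$ is joined in a round with $d(p,p')\le\rho\le29\,d(p,p')$, so its walk has length at most $52\cdot29\,d(p,p')\le3000\,d(p,p')$ in each grade.

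A round adds length at most $11q^{1-j}\rho\,\#U$ to $N_j$, and a further $33\rho\,\#U$ to $N_0$. By \eqref{eq:amortize}, the sum of $\rho\,\#U$ over all rounds is at most $109\mst(T')$. Including the initial tree, we obtain $|N_0|\le\big(1+109(11q+33)\big)\mst(T')\le3000\,q\mst(T')$, and $|N_j|\le1199\,q^{1-j}\mst(T')$ for $j\ge1$.
\end{proof}

\section{Tightness of the relaxation}\label{sec:tight}

We now combine the backbones for all values of $M$ into one routing. Each material climbs from its source through increasingly sparse backbones and then descends to its sink. Graded spanners provide the connections between consecutive backbones.

\subsection{A routing for all costs}

\begin{theorem}[simultaneous routing]\label{thm:routing}
Assume that every subset of $T$ has a graded spanner with parameters $(\sigma;\lambda_0,\dots,\lambda_J)$, and set $\theta_j=6\lambda_j/\sigma$. Then there is a routing $P$ such that for every cost function $\tau$,
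\[
\calE_\tau(P)\le240\,\sigma\,\calR_{\tau^*}\qquad\text{with}\qquad\tau^*(w)=\sum_{j=0}^J\theta_j\,\tau(w/\theta_j).
\]
\end{theorem}
\begin{proof}
Let $\calF$ be a family of backbones that contains the backbone without edges and a backbone with $A(F)=0$, and that satisfies
\begin{equation}\label{eq:family}
\min_{F\in\calF}\big(M|F|+A(F)\big)\le\kappa\,\calR_M\qquad\text{for all }M>0 .
\end{equation}
By Proposition~\ref{prop:backbone}, the finite family of all backbones has these properties with $\kappa=40$.

\emph{Step 1: Levels.} For each $F\in\calF$, round $|F|$ and $A(F)$ up to integer powers of $2$, leaving $0$ unchanged. Among the resulting pairs, keep those that are minimal in the componentwise order, and choose one backbone for each. We obtain backbones $F_0,\dots,F_L$ with rounded pairs $(b_k,a_k)$ such that
\begin{equation}\label{eq:levels}
a_0=0,\qquad b_L=0,\qquad b_{k+1}\le\tfrac12b_k,\qquad a_k\le\tfrac12a_{k+1}.
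\end{equation}
Moreover, for every $F\in\calF$ there is an index $h$ with $b_h\le2|F|$ and $a_h\le2A(F)$.

\emph{Step 2: Clusters.} Fix $k<L$. Call two components $K,K'$ of $F_k\cup F_{k+1}$ \emph{linked} if $d(K,K')\le2\min\{|K|,|K'|\}$. A \emph{cluster} is the vertex set of a maximal family of components connected by links.

In each cluster choose a rooted spanning tree of links, and charge every link to its child component $K$. The link has length at most $2|K|$. Hence the sum of $\mst(T')$ over all clusters $T'$ is at most $3(b_k+b_{k+1})$. Choose a graded spanner for each cluster, and let $N_{k,j}$ be the union of their graphs of grade $j$. Then
\begin{equation}\label{eq:Nkj}
|N_{k,j}|\le3\lambda_j(b_k+b_{k+1}).
\end{equation}

\emph{Step 3: Routes.} Fix a material $i$, and write $r_{i,k}=r_i(F_k)$. Since $r_{i,0}=0$ and $r_{i,L}=d_i$, there is a least $n\in\{1,\dots,L\}$ with $r_{i,n}=d_i$. For $k<n$, choose $s_{i,k},t_{i,k}\in T_i(F_k)$ with
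\[
d(s_i,s_{i,k})+d(t_i,t_{i,k})=r_{i,k}.
\]
Then $s_{i,0}=s_i$ and $t_{i,0}=t_i$. The material will visit, in this order, the points
\[
s_{i,0},\ s_{i,1},\ \dots,\ s_{i,n-1},\ t_{i,n-1},\ \dots,\ t_{i,1},\ t_{i,0}.
\]
For $k<n-1$, its \emph{legs of level $k$} are the pairs $(s_{i,k},s_{i,k+1})$ and $(t_{i,k+1},t_{i,k})$. Its only leg of level $k=n-1$ is $(s_{i,k},t_{i,k})$. By the triangle inequality and $r_{i,n}=d_i$, the legs of level $k$ have total length at most $r_{i,k}+r_{i,k+1}\le2d_i$.

Both endpoints of such a leg lie in components of $F_k\cup F_{k+1}$ of length at least $d_i$. These components are equal or linked, so the endpoints belong to the same cluster. We replace the leg by the walk provided by the graded spanner of this cluster. Concatenating all walks and erasing loops gives $P_i$.

Every edge of $P_i$ thus has a level $k$ and a grade $j$, and it belongs to $N_{k,j}$. If $\Lambda_{i,k,j}$ denotes the total length of these edges, then
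\begin{equation}\label{eq:Lambda}
\sum_iw_i\Lambda_{i,k,j}\le\sigma(a_k+a_{k+1}).
\end{equation}

\emph{Step 4: Rent-or-buy costs.} Let $M>0$. For each grade $j$, choose $F^j\in\calF$ attaining the minimum in \eqref{eq:family} for the parameter $\theta_jM$, and let $h_j$ be the corresponding index from Step 1. On the edges of the graphs $N_{k,j}$ with $k\ge h_j$, we bound $\tau_M$ by $M$ for each of the two directions. On all other edges we use $\tau_M(w)\le w$. With \eqref{eq:levels}--\eqref{eq:Lambda}, this gives
\begin{align*}
\calE_M(P)&\le\sum_j\Big(2M\sum_{h_j\le k<L}3\lambda_j(b_k+b_{k+1})+\sum_{k<h_j}\sigma(a_k+a_{k+1})\Big)\\
&\le\sum_j\big(18\lambda_jMb_{h_j}+3\sigma a_{h_j}\big)
\le6\sigma\sum_j\big(\theta_jM|F^j|+A(F^j)\big).
\end{align*}
By \eqref{eq:family}, we conclude that
\begin{equation}\label{eq:key}
\calE_M(P)\le6\kappa\sigma\sum_j\calR_{\theta_jM}\qquad\text{for all }M>0 .
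\end{equation}

\emph{Step 5: General costs.} Let $\tilde\tau=\sum_k\nu_k\tau_{M_k}$ be as in Lemma~\ref{lem:decomp}. Since $\tau_{\theta M}(w)=\theta\,\tau_M(w/\theta)$, we have
\[
\sum_{j,k}\nu_k\,\tau_{\theta_jM_k}(w)=\sum_j\theta_j\,\tilde\tau(w/\theta_j)\le\tau^*(w).
\]
Hence \eqref{eq:key} and \eqref{eq:superadd} yield
$\calE_\tau(P)=\sum_k\nu_k\calE_{M_k}(P)\le6\kappa\sigma\,\calR_{\tau^*}$.
\end{proof}

\subsection{Power costs}

The following result and Proposition~\ref{prop:network} together prove Theorem~\ref{thm:main}.

\begin{corollary}[tightness for power costs]\label{cor:power}
Let $X$ be any metric space, and let $\tau(w)=w^\alpha$ with $0\le\alpha\le1$. Then
\[
\calR_\tau\le\calD_\tau\le2\cdot10^7\,\calR_\tau .
\]
In particular, there is a calibration whose value is at least $\calD_\tau/(2\cdot10^7)$.
\end{corollary}
\begin{proof}
For $\alpha=1$, the functions $\varphi_i=w_i\,d(s_i,\cdot)$ form a calibration, and hence $\calR_\tau=\calD_\tau=\sum_iw_id_i$.

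For $\alpha<1$, use Theorem~\ref{thm:spanner} with $q=2^{1/(1-\alpha)}\ge2$. Then $\theta_j=6q^{1-j}$, and
\[
\tau^*=\Big(\sum_j\theta_j^{1-\alpha}\Big)\tau\le6\sum_{j\ge0}2^{1-j}\,\tau=24\,\tau .
\]
Theorem~\ref{thm:routing} gives the factor $240\cdot3000\cdot24<2\cdot10^7$. The last statement follows from Proposition~\ref{prop:dual}.
\end{proof}

\subsection{General concave costs}

For particular geometries, we can use ordinary light spanners in Theorem~\ref{thm:routing}. We need two known results, both of which come with polynomial-time constructions.
\begin{itemize}
\item Every finite subset of a metric space of doubling dimension $n$ has a graded spanner with $J=0$, $\sigma=2$, and $\lambda_0$ depending only on $n$ \cite{Gottlieb}.
\item Every set of vertices of a planar network has a graded spanner with $J=0$, $\sigma=2$, and an absolute constant $\lambda_0$. The spanner may use other vertices of the network \cite{Klein}.
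\end{itemize}

\begin{corollary}[tightness for concave costs]\label{cor:concave}
In each of the following cases there is one routing $P$ that satisfies the stated estimate for all indicated cost functions $\tau$. Here $C$ is an absolute constant.
\begin{enumerate}
\item If $X$ has doubling dimension at most $n$, or if $X=\R^n$, then $\calE_\tau(P)\le C_n\calR_\tau$ for all $\tau$, with $C_n$ depending only on $n$.
\item If $X$ is a planar network, then $\calE_\tau(P)\le C\,\calR_\tau$ for all $\tau$.
\item If $X$ is arbitrary and $m\ge3$, then $\calE_\tau(P)\le C\,\frac{\log m}{\log\log m}\,\calR_\tau$ for all $\tau$.
\item If $X$ is arbitrary, then $\calE_\tau(P)\le\frac{CK}{1-\alpha}\,\calR_\tau$ for all $K\ge1$, $\alpha\in[0,1)$, and $\tau$ such that $\tau(tw)\le Kt^\alpha\tau(w)$ for all $t\ge1$ and $w>0$.
\end{enumerate}
\end{corollary}
\begin{proof}
By \eqref{eq:scaling}, we have $\tau^*\le\sum_j\max\{\theta_j,1\}\,\tau$. With the spanners above, this proves (i) and (ii).

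With the spanners of Theorem~\ref{thm:spanner}, the sum is at most $12q+1+\log_q(2m)$. Choosing $q=2+\sqrt{\log m}$ gives (iii).

For (iv), take $q=2$, so that $\theta_j=12\cdot2^{-j}$. The terms of $\tau^*$ with $\theta_j\ge1$ sum to at most $24\tau$. Each remaining term is at most $K\theta_j^{1-\alpha}\tau$, and these sum to at most $K\tau/(1-2^{\alpha-1})\le2K\tau/(1-\alpha)$.
\end{proof}

\begin{remark}[sharpness of (iii)]
No routing that is independent of $\tau$ can improve the order in (iii). There are connected graphs with $N$ vertices, $m\asymp N\log N$ edges of unit length, and girth $\gamma\gtrsim\log N/\log\log N$ \cite{ES}. Let each edge define a material of weight $1$ between its endpoints. As in Proposition~\ref{prop:network}, it suffices to consider routings along edges.

If a routing uses at least $m/2$ edges, its cost for $\tau(w)=w^0$ is at least $m/2$, whereas a spanning tree has cost at most $2N$. Otherwise, half of the materials avoid their own edge. The cost for $\tau(w)=w$ is then at least $(\gamma-1)m/2$, whereas the optimum is $m$.
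\end{remark}

\section{Algorithmic solution}\label{sec:algorithm}

The only nonconstructive step above was the use of all backbones in \eqref{eq:family}. A small random family suffices. Let $w_{\min}=\min_iw_i$ and $w_{\mathrm{tot}}=\sum_iw_i$, and let $\Delta$ be the ratio of the largest to the smallest distance between distinct terminals.

\begin{theorem}[constant-factor approximation]\label{thm:algorithm}
Let $0<\eta<1$. With probability at least $1-\eta$, a randomized algorithm returns routings that satisfy the bounds of Corollaries~\ref{cor:power} and~\ref{cor:concave}, with the constants multiplied by $4$. It uses only the distances between terminals, except in the planar case, where it also uses the network. Its number of operations is polynomial in $m$, $\log\Delta$, $\log(w_{\mathrm{tot}}/w_{\min})$, $\log(1/\eta)$, and, in the planar case, the size of the network.
\end{theorem}
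\begin{proof}
Let $M_k=2^kw_{\min}$ for $k=0,\dots,k_*$, where $k_*$ is the least integer with $M_{k_*}\ge w_{\mathrm{tot}}$. For each $k$, run the procedure of Proposition~\ref{prop:backbone} independently $\lceil\log_2((k_*+1)/\eta)\rceil$ times. Let $\calF$ consist of all results and the backbone without edges. By Markov's inequality, with probability at least $1-\eta$ there is for every $k$ a backbone $F\in\calF$ with $M_k|F|+A(F)\le80\,\calR_{M_k}$.

In this event, \eqref{eq:family} holds with $\kappa=160$:
\begin{itemize}
\item For $M_k\le M\le2M_k$, use the backbone for $M_k$ and $\calR_{M_k}\le\calR_M$.
\item For $M\le M_0$, use the backbone for $M_0$. It has $A(F)=0$, and $\calR_M=(M/M_0)\calR_{M_0}$.
\item For $M\ge w_{\mathrm{tot}}$, use the backbone without edges. It has $A(F)=\sum_iw_id_i=\calR_M$.
\end{itemize}
The levels, clusters, and routes in the proof of Theorem~\ref{thm:routing} are explicit. The construction in Theorem~\ref{thm:spanner} has $O(1+\log\Delta)$ rounds, each of which adds $O(m)$ segments to the auxiliary tree. The map $\iota$ is needed only for the analysis, since the walks in $N_0$ can be found as shortest paths. Hence all steps take polynomially many operations.
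\end{proof}

By the hardness result of \cite{Andrews}, a constant factor for all concave costs on all networks is not to be expected. Theorem~\ref{thm:algorithm} shows that either a power law for the cost, or a planar or finite-dimensional geometry, removes this obstruction.

\section{Conclusion}

The convex relaxation of multimaterial branched transport can fail to be exact on an open set of data. For power costs, it nevertheless determines the optimal cost up to a universal factor, on every network and for any number of materials. The same holds for all concave costs in $\R^n$ and on planar networks, where a single routing serves all of them.

Several questions remain. Our constant is far from the small gap in Proposition~\ref{prop:inexact}, and its true value is unknown even for $c(v)=|v|_2$ in the plane. For general concave costs on general networks, Corollary~\ref{cor:concave}\,(iii) is sharp for routings independent of the cost, but we do not know the exact growth of $\calD_\tau/\calR_\tau$. Finally, our argument needs the cost of a set of materials to depend only on its total weight. It would be interesting to know which other costs on $\calM$ lead to a relaxation that is tight uniformly in $m$.

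\end{document}
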